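\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{thm-defi}[thm]{Theorem-Definition}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\KHI}{\mathit{KHI}}

\title[Cobordisms that are ribbon up to homotopy]{Real Cosections and Instanton Homology of Cobordisms That Are Ribbon up to Homotopy}
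\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a smooth homology cobordism induces an injection on instanton Floer homology whenever it has the homotopy type of a $2$-complex relative to its incoming end. This was known for cobordisms without $3$-handles. The main step shows that the zero-energy part of a cobordism map is invariant modulo $2$ under five-dimensional $h$-cobordism. As an application, we obtain injectivity on instanton knot homology for the corresponding class of concordances.
\end{abstract}

\tableofcontents

\section{Introduction}

A cobordism $W\colon Y_-\to Y_+$ of $3$-manifolds is called ribbon if it is built from $Y_-\times I$ with $1$- and $2$-handles only. The basic examples are the exteriors of ribbon concordances, introduced by Gordon \cite{Gordon}. He showed that for these $\pi_1(Y_-)\to\pi_1(W)$ is injective and $\pi_1(Y_+)\to\pi_1(W)$ is surjective. Concordances with these two properties are called homotopy-ribbon.

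Floer homology gives a second sense in which $Y_-$ is simpler than $Y_+$. Zemke \cite{Zemke} proved that ribbon concordances induce injections on knot Floer homology. Miller--Zemke \cite{MZ} extended this to strongly homotopy-ribbon concordances, whose exteriors have no $3$-handles. Daemi--Lidman--Vela-Vick--Wong \cite{DLVW} proved injectivity for ribbon homology cobordisms, in both the instanton and the Heegaard Floer theories.

Gordon's conclusions depend only on the homotopy type of the pair $(W,Y_-)$. The Floer-theoretic proofs need an actual handle decomposition, and in dimension four there is no general way to remove handles which are homotopically superfluous. Moreover, cobordism maps are not homotopy invariants, since they detect exotic smooth structures. This leaves the question of whether injectivity is nevertheless a consequence of the homotopy type. To our knowledge it has been open even when $W$ is an $h$-cobordism. We answer it affirmatively for instanton homology.

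\subsection*{Statement of results}
We say that $W$ is \emph{ribbon up to homotopy} if there is a homotopy equivalence $K\to W$ relative to $Y_-$, where $K$ is obtained from $Y_-$ by attaching finitely many cells of dimension at most two. Write $I(Y;\bF)_w$ for the instanton homology of an admissible pair $(Y,w)$ over a field $\bF$.

\begin{thm*}[Theorem~\ref{main}]
Let $(W,w)\colon (Y_-,w_-)\to(Y_+,w_+)$ be a smooth rational homology cobordism of admissible pairs which is ribbon up to homotopy, and let $h=|H_1(W,Y_-;\bZ)|$. Then
$$I(W)\colon I(Y_-;\bF)_{w_-}\longrightarrow I(Y_+;\bF)_{w_+}$$
is injective in each of the following cases:
\begin{enumerate}
\item $h$ is odd and $\bF$ has characteristic $0$ or $2$;
\item the equivalence $K\to W$ is simple and $h\neq0$ in $\bF$.
\end{enumerate}
\end{thm*}

The first case includes every homology cobordism for which $\pi_1(Y_-)\to\pi_1(W)$ is bijective and $\pi_1(Y_+)\to\pi_1(W)$ is surjective (Lemma~\ref{criterion}). By \cite{Chapman}, the second includes every smooth structure on a ribbon rational homology cobordism.

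The proof uses the part $\phi_0(X)$ of the chain map of a cobordism $X$ which counts solutions of nearly zero energy.

\begin{thm*}[Theorem~\ref{hcob}]
If $X$ and $X'$ are smoothly $h$-cobordant relative to the boundary, then $\phi_0(X)$ and $\phi_0(X')$ are chain homotopic modulo $2$. If they are $s$-cobordant, this holds over $\bZ$ up to an overall sign.
\end{thm*}

The middle level of the $h$-cobordism is a common stabilization of $X$ and $X'$, on which the usual invariants vanish. In small energy, however, each $2$-sphere gives linear functionals which annihilate the curvature to first order. These act as real cosections of the obstruction space, and they let us define a reduced map on the middle level. We show that this map computes both $\phi_0(X)$ and $\phi_0(X')$.

\begin{cor*}[Theorems~\ref{framed} and~\ref{knots}]
A smooth $h$-cobordism of $3$-manifolds induces an isomorphism on framed instanton homology in characteristics $0$ and $2$. A smooth concordance from $J_-$ to $J_+$ whose exterior is ribbon up to homotopy induces an injection $\KHI(J_-,j)\to\KHI(J_+,j)$ in every Alexander grading $j$.
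\end{cor*}

We do not prove that Gordon's two conditions alone suffice (see Remark~\ref{limits}), and we make no claim about Heegaard Floer homology.

Several ideas come from earlier work. Passing to the double of $W$, and the computation for an actual ribbon cobordism, are from \cite{DLVW}. The energy filtration goes back to \cite{FS}; see also \cite{Daemi}. Cosections were introduced by Kiem--Li \cite{KL}, and real cosections in a smooth setting were studied by Savvas \cite{Savvas}. Varying a definite subspace of a quadratic obstruction space is a technique of Borisov--Joyce \cite{BJ}. No theorem from these last three papers is needed below.

\subsection*{Layout of the paper}
\S2 recalls instanton homology and defines $\phi_0$. The cosections and the reduced map are constructed in \S3. Invariance under $h$-cobordism is proved in \S4 and the main theorem in \S5. Framed homology and knots are treated in \S6.

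\subsection*{Notation and conventions}
Manifolds are smooth and oriented. Three-manifolds and cobordisms are compact and connected. We write $\hat X$ for a cobordism $X$ with cylindrical ends attached, and $\simeq$ for chain homotopy.

Connections are $U(2)$-connections with fixed determinant, taken modulo gauge transformations of determinant one. The adjoint $\mathfrak{su}(2)$-bundle is $\fg$, the trace-free curvature is $F_A$, and $A$ is called flat if $F_A=0$. We give $\fg$ the inner product $-\operatorname{tr}(\xi\eta)/8\pi^2$. For $\fg$-valued $2$-forms on a region $S$ we put
$$q_S(\alpha,\beta)=\int_S\langle\alpha\wedge\beta\rangle,\qquad q_S(\alpha)=q_S(\alpha,\alpha)=\|\alpha^+\|^2-\|\alpha^-\|^2 .$$
Norms without a subscript are $L^2$ norms.

\section{Background on Instanton Homology and Energy}

\subsection{Floer complexes}
A pair $(Y,w)$ of a closed $3$-manifold and a Hermitian line bundle is \emph{admissible} if $c_1(w)$ is odd on some closed oriented surface. Every flat connection with determinant $w$ is then irreducible. A cobordism of pairs carries a line bundle extending the given ones, which we often omit from the notation.

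We use the standard construction, with its compactness, gluing and orientation theorems, as in \cite{Don02} and \cite[\S3]{KM11}. For a generic holonomy perturbation, the Chern--Simons functional has finitely many critical points, all irreducible and non-degenerate. They freely generate a complex $C(Y)$, whose differential $d$ counts trajectories of index one. A cobordism $X$ gives a chain map $\phi(X)$ counting solutions of index zero on $\hat X$. The induced map $I(X)$ is defined up to an overall sign and respects composition.

All holonomy perturbations on $\hat X$ will be supported on the ends and have norm at most $\delta$. The symbol $o(1)$ refers to $\delta\to0$. Outside a collar, the perturbed functional decreases along an end $E$, and $F_A^+=O(\delta)$ pointwise on $E$. Hence a solution satisfies
\begin{equation}\label{ends}
-q_E(F_A)\ \geq\ \|F_A\|^2_{L^2(E_1)}-O(\delta)
\end{equation}
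for every segment $E_1\subset E$ of unit length. The same holds on $\bR\times Y$.

\subsection{Light solutions}
The topological energy of a connection on $\hat X$ or on a cylinder is $-q(F_A)$. For small $\delta$, each critical point is close to a unique component of the space of flat connections. Extend a connection $A$ with critical limits by short paths to these components, and let $\lambda(A)$ be the topological energy of the result. Then $\lambda$ is additive under concatenation and
\begin{equation}\label{rounding}
\lambda(A)=-q(F_A)+o(1).
\end{equation}

The Chern--Simons functional has finitely many critical values modulo $\bZ$. Thus $\lambda$ takes values in a closed discrete subset of $\bR$, independent of $\delta$ and of the metric. By \eqref{ends} and \eqref{rounding}, every solution has $\lambda\geq0$ once $\delta$ is small. The required bound on $\delta$ does not depend on the metric in the interior of $X$.

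\begin{defi}
A solution is \emph{light} if $\lambda(A)=0$. We write $d_0$ and $\phi_0(X)$ for the parts of $d$ and $\phi(X)$ which count light solutions.
\end{defi}

Light solutions cannot bubble, and every piece of a broken limit of light solutions is light. Therefore $d_0^2=0$ and $\phi_0(X)$ is a chain map for $d_0$. Chain homotopies between such maps always refer to $d_0$.

\begin{lem}\label{lift}
If $\phi_0(X)$ is a quasi-isomorphism over a field $\bF$, then $I(X)$ is an isomorphism over $\bF$. If $\bF=\bF_2$, it is also an isomorphism in characteristic $0$.
\end{lem}

\begin{proof}
With fixed limits, raising $\lambda$ by one raises the index by eight. So there are a real function $c$ on the critical points and a constant $c_X$ such that a connection from $\alpha$ to $\beta$ satisfies
$$\lambda(A)=c(\alpha)-c(\beta)+\tfrac18\ind(A)+c_X,$$
where the constant is zero on a cylinder.

Let $\partial$ and $\partial_0$ be the differentials of the mapping cones of $\phi(X)$ and $\phi_0(X)$. Weight each solution by $T^{\lambda(A)}$ to obtain a matrix $\partial_T$ over the domain $\bF[T^{\bR_{\geq0}}]$. Its constant term is $\partial_0$, so its rank is at least that of $\partial_0$. By the formula above, $\partial_T$ is obtained from $\partial$ by multiplying rows and columns by powers of $T$, so it has the same rank as $\partial$. A finite-dimensional complex is acyclic exactly when its differential has rank half the dimension, which is the largest possible. This proves the first claim.

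For the second, the integral cone is free of finite rank. If it is acyclic modulo $2$, it is rationally acyclic.
\end{proof}

\section{Real Cosections and the Reduced Map}

Throughout this section $Z$ is a cobordism of admissible pairs.

\subsection{Cosections from simply connected domains}

\begin{defi}
A \emph{block} is a pair $(N,\tau)$, where $N$ is a compact, simply connected, codimension zero submanifold of the interior of $Z$, and $\tau$ is a closed real $2$-form supported in the interior of $N$.
\end{defi}

Fix a metric on $N$. We need the following form of Uhlenbeck's gauge fixing theorem. If $\|F_A\|_{L^4(N)}$ is small, then $\fg|_N$ has a trivialization in which $A=d+a$, with $a$ small in $L^4_1$ and
\begin{equation}\label{coulomb}
d^*a=0,\qquad *a|_{\partial N}=0,\qquad \|a\|_{L^2_1(N)}\leq C\|F_A\|_{L^2(N)}.
\end{equation}
This trivialization is unique up to a constant rotation and depends smoothly on $A$.

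Indeed, the only flat connection on $N$ is trivial, so existence and uniqueness follow from weak compactness and the local slice theorem \cite{Wehrheim}. Since $H^1(N;\bR)=0$, we have $\|a\|_{L^2_1}\leq C\|da\|\leq C\|F_A\|+C\|a\|_{L^4}^2$. The last term can be absorbed, which gives the estimate.

Let $\fg_N(A)$ be the oriented three-dimensional space of sections of $\fg|_N$ which are constant in this trivialization. It depends equivariantly on $A$. When $A$ is flat, it consists of the parallel sections.

\begin{lem}\label{cosection}
For $\xi\in\fg_N(A)$ we have
$$|q_Z(F_A,\tau\xi)|\leq C\,\|F_A\|^2_{L^2(N)}\,|\xi| .$$
\end{lem}

\begin{proof}
In the gauge \eqref{coulomb}, $F_A=da+\frac12[a\wedge a]$. The form $\tau\xi$ is closed and compactly supported, so it pairs to zero with $da$. The remaining term is bounded by $C\|a\|^2|\xi|$.
\end{proof}

Thus the functionals $q_Z(\,\cdot\,,\tau\xi)$ vanish on every limiting direction of the curvature near the flat locus. This is the analogue of cone reduction for a cosection \cite{KL}. It does not involve the anti-self-duality equation or its metric.

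\subsection{The reduced equation}
Let $(N_i,\tau_i)$ be finitely many blocks, which may overlap. Put
$$\cH_A=\bigoplus_i\fg_{N_i}(A),\qquad \iota\colon\cH_A\to\Omega^2(Z;\fg),\qquad \iota\big((\xi_i)_i\big)=\sum_i\tau_i\xi_i .$$
Note that $|\iota v|\leq C|v|$ pointwise.

\begin{defi}\label{datum}
A \emph{reduction datum} consists of such blocks, a metric $g$ on $Z$, a compact domain $\Omega\subset Z$ containing the blocks, and a smooth gauge-invariant subbundle $V\subset\cH$ over
$$\cU=\{A:\ \|F_A\|_{L^4(\Omega)}\leq\varepsilon\},$$
such that $q_Z(\iota v)\geq c|v|^2$ for some $c>0$ and all $v\in V$.
\end{defi}

We allow ourselves to decrease $\varepsilon$. A \emph{reduced solution} is a pair $(A,v)$, where $A\in\cU$ is a connection on $\hat Z$ with critical limits and $v\in V_A$, which satisfies the usual perturbed equation on the ends and
\begin{equation}\label{reduced}
F_A^+=(\iota v)^++p\qquad\text{on }Z .
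\end{equation}
Here $p$ is a self-dual term used only for transversality, with $L^2$ and $L^\infty$ norms at most $\delta$.

\begin{prop}\label{apriori}
Fix a sufficiently small $\varepsilon$. For small $\delta$, every reduced solution has $\lambda\geq0$, and the light ones satisfy
$$\|F_A\|_{L^2(Z)}+|v|+\|F_A\|_{L^4(\Omega)}=o(1).$$
These statements are uniform over compact families of data, and over all changes of the interior metric outside a fixed neighbourhood of $\Omega$.
\end{prop}

\begin{proof}
On $Z$ write $F_A=\iota v+p+\nu$ with $\nu$ anti-self-dual. Then
\begin{align*}
q_Z(F_A)&=q_Z(F_A-\iota v)+2q_Z(F_A,\iota v)-q_Z(\iota v)\\
&\leq\|p\|^2-\|\nu\|^2+C\varepsilon\|F_A\|_{L^2(Z)}|v|-c|v|^2,
\end{align*}
by Lemma~\ref{cosection} and the bound $\|F_A\|_{L^2(\Omega)}\leq C\varepsilon$. We also have $\|F_A\|_{L^2(Z)}\leq C|v|+\|p\|+\|\nu\|$. For small $\varepsilon$ the mixed term can therefore be absorbed, and we get
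\begin{equation}\label{coercive}
-q_Z(F_A)\ \geq\ c'\big(\|F_A\|^2_{L^2(Z)}+|v|^2\big)-2\|p\|^2
\end{equation}
with $c'>0$.

Adding \eqref{ends} for the two ends gives $\lambda\geq-o(1)$, so $\lambda\geq0$ by discreteness. If $\lambda=0$, the same inequalities show that $|v|=o(1)$, and that the $L^2$ norm of $F_A$ is $o(1)$ on $Z$ and on every unit segment of the ends. By the equation, $F_A^+=o(1)$ pointwise. On a small ball $B$ with a smaller concentric ball $B'$, elliptic regularity in Uhlenbeck's gauge gives
$$\|F_A\|_{L^4(B')}\leq C\big(\|F_A\|_{L^2(B)}+\|F_A^+\|_{L^4(B)}\big).$$
Covering $\Omega$ by such balls finishes the proof. The constants involve the metric only near $\Omega$ and on the ends.
\end{proof}

In particular, light solutions stay away from the boundary of $\cU$. The last step also applies on any larger fixed domain. So for small $\delta$, the set of light solutions is unchanged if we decrease $\varepsilon$ or enlarge $\Omega$.

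\begin{thm-defi}\label{reducedmap}
For small $\delta$, counting light reduced solutions of index zero defines a chain map $\phi_0(Z,V)$ modulo $2$, which we call the \emph{reduced map}. A path of reduction data gives a chain homotopy between the reduced maps at its endpoints. If the bundles $V$ are oriented, both statements hold over $\bZ$.
\end{thm-defi}

\begin{proof}
The trivializations \eqref{coulomb} have one more derivative than $A$. Hence the dependence of $\iota v$ on $A$ adds a compact operator to the linearization. The problem is Fredholm, with index the usual one plus the rank of $V$. Its determinant line is the usual one tensored with $\det V$.

Light solutions are nearly flat on a collar of $\partial Z$, hence irreducible there. Let $p$ be a generic small sum of smooth compactly supported self-dual forms, multiplied by cut-off functions on slices for the gauge action on an interior domain. An element of the cokernel orthogonal to all such terms vanishes on $Z$, and then on the ends by unique continuation. So the light moduli spaces can be made regular, also along a path.

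By Proposition~\ref{apriori} there is no bubbling, $v$ is bounded, and no sequence approaches the boundary of $\cU$. The right side of \eqref{reduced} is pointwise bounded, which gives local $L^r_1$ bounds on $A$ for all finite $r$. The usual bootstrapping then gives convergence in the interior of $Z$. Thus sequences of light solutions converge up to breaking on the ends. Since every piece of a limit has $\lambda\geq0$, every piece is light. The equation on the ends is unchanged, so the usual gluing theorem at a non-degenerate critical point applies. Counting the ends of the one-dimensional moduli spaces gives the chain map and chain homotopy identities.
\end{proof}

\section{Invariance under $h$-Cobordism}

\subsection{Connected sums}
Let $Z=X\#Q_1\#\cdots\#Q_m$, where each $Q_i$ is an $S^2$-bundle over $S^2$ on which $w$ is trivial. Let $N_i$ be the complement of a ball in $Q_i$, and let $\tau_i$ be a closed form supported in its interior with $\int\tau_i^2>0$. The blocks are disjoint and $q_Z(\tau_i\xi)=|\xi|^2\int\tau_i^2$. Hence $V=\cH$ and $\Omega=\bigcup N_i$ define a reduction datum, and $V$ is oriented.

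\begin{prop}\label{sum}
For small $\delta$ we have $\phi_0(Z,\cH)\simeq\pm\phi_0(X)$.
\end{prop}

\begin{proof}
First consider the equation $F_A^+=\tau_i^+\xi$ on the trivial bundle over the closed manifold $Q_i$. Here $q(F_A)=0$, so by \eqref{coercive} the only solution in $\cU$ is the trivial connection with $\xi=0$. Its linearization is
$$(a,\xi)\longmapsto d^+a-\tau_i^+\xi .$$
We have $b_1(Q_i)=0$ and $b^+(Q_i)=1$. The class of $\tau_i$ has a non-zero self-dual part, because its square is positive. So the linearization is an isomorphism modulo gauge.

Choose the holonomy perturbations so that the moduli spaces on $\hat X$ are regular, and take $p=0$. Let $g_r$ be connected sum metrics with neck parameter $r\to0$, conformally rescaled to be independent of $r$ near the $N_i$. Proposition~\ref{apriori} holds uniformly in $r$. So we may fix $\delta$ first and then compute the reduced map with any $g_r$.

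As $r\to0$, a sequence of light reduced solutions has small energy on $Z$. After removing singularities, a subsequence converges to the trivial solution on each $Q_i$ and to a possibly broken light solution on $\hat X$. The sums lower the index by $3m$, and $\cH$ has rank $3m$, so the limit has the same index. If this index is zero, the limit is unbroken. If it is negative, there is no such sequence.

The gluing theorem for connected sums \cite[\S\S7.2--7.3]{DK} describes the solutions of the equation taken modulo a lift of the obstruction space supported away from the necks. Near a given limit and for small $r$, they are regular and are parametrized by the gluing parameters modulo stabilizers. Our lift is $\bigoplus\tau_i^+\fg_{N_i}(A)$. Its dependence on $A$ contributes only a quadratic term supported away from the necks, because $\xi=0$ in the limit, so the same contraction argument applies. Each gluing parameter in $SO(3)$ is cancelled by the stabilizer of the trivial connection on $Q_i$.

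We obtain a bijection between the light solutions of index zero on $\hat X$ and the light reduced solutions of index zero on $\hat Z$. By excision of determinant lines \cite{Don87}, it respects orientations up to an overall sign.
\end{proof}

\subsection{The middle level}

\begin{thm}\label{hcob}
Let $X$ and $X'$ be cobordisms between the same admissible pairs. Let $\cV$ be a smooth $h$-cobordism from $X$ to $X'$ relative to the boundary, over which the line bundles extend. For small $\delta$,
$$\phi_0(X)\simeq\phi_0(X')\pmod 2 .$$
If $\cV$ is an $s$-cobordism, then $\phi_0(X)\simeq\pm\phi_0(X')$ over $\bZ$.
\end{thm}

\begin{proof}
If $w$ is odd on a spherical class of $\cV$, then neither $X$ nor $X'$ carries a flat connection. Both maps then vanish for small $\delta$, by Proposition~\ref{apriori} with $V=0$ and Uhlenbeck compactness. So assume that $w$ is even on spherical classes.

Let $\pi=\pi_1(\cV)$. By handle trading, $\cV$ has a decomposition with $m$ handles of index two, $m$ of index three, and no others \cite[\S7.1]{FQ}. The $2$-handles are attached along null-homotopic, hence trivial, circles. The same is true upside down. So the middle level has two descriptions
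$$Z=X\#Q_1\#\cdots\#Q_m=X'\#Q_1'\#\cdots\#Q_m'$$
as a sum with $S^2$-bundles over $S^2$. The fibre $a_i$ of $Q_i$ is the belt sphere of a $2$-handle, and the fibre $b_j$ of $Q_j'$ is the attaching sphere of a $3$-handle. Their $\bZ\pi$-intersection matrix $L$ is the boundary map of the handle complex, so it is invertible. In the case of an $s$-cobordism we can arrange that $L$ is the identity.

Since $w$ is even on the summands, tensoring the $U(2)$-bundle with a line bundle makes it trivial on either family of them. This does not change the moduli spaces, apart from an overall sign in their orientations.

Let $a_i^*$ and $b_j^*$ be sections of $Q_i$ and $Q_j'$, meeting the fibres positively. For a large integer $M$, choose blocks $(N_i,\tau_i)$ and $(N_j',\tau_j')$ in the summands, with $\tau_i$ dual to $Ma_i+a_i^*$ and $\tau_j'$ dual to $Mb_j+b_j^*$. These classes have positive square. Let $\cH$ and $\cH'$ be the corresponding bundles. By Proposition~\ref{sum}, it suffices to compare $\phi_0(Z,\cH)$ and $\phi_0(Z,\cH')$.

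Suppose that $A$ is flat on $Z$, with adjoint holonomy $\rho\colon\pi\to SO(3)$. Then $\tau_i\xi$ and $\tau_j'\xi'$ are dual to spheres with parallel coefficients. The pairing $q_Z(\iota v,\iota v')$ between $\cH_A$ and $\cH_A'$ is their twisted intersection number, so its matrix is
\begin{equation}\label{pairing}
M^2\rho(L)+O(M).
\end{equation}
The error term and $\rho(L)^{-1}=\rho(L^{-1})$ are bounded independently of the orthogonal representation $\rho$. We may therefore fix $M$ so that the pairing is non-degenerate for every flat $A$.

Now take $\Omega=Z$. If $\|F_{A_k}\|_{L^4(Z)}\to0$, then after gauge transformations a subsequence converges weakly in $L^4_1$ to a flat connection, and the trivializations \eqref{coulomb} converge uniformly to parallel ones. Hence the pairing is non-degenerate on all of $\cU$ for small $\varepsilon$. Define an isomorphism $P\colon\cH\to\cH'$ by
$$q_Z(\iota Pv,\iota v')=q_Z(\iota v,\iota v')\qquad\text{for all }v'\in\cH',$$
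and for $t\in[0,1]$ put
$$V_t=\big\{v_t=\big((1-t)v,\ tPv\big):\ v\in\cH\big\}\subset\cH\oplus\cH' .$$
These are subbundles of rank $3m$, with $V_0=\cH$ and $V_1=\cH'$. Since $q_Z(\iota v,\iota Pv)=q_Z(\iota Pv)$ and $2t-t^2\geq t^2$, we have
$$q_Z(\iota v_t)=(1-t)^2q_Z(\iota v)+(2t-t^2)\,q_Z(\iota Pv)\ \geq\ c|v_t|^2 .$$
Together with a path between two fixed connected sum metrics, the $V_t$ form a path of reduction data. All of these choices precede the choice of $\delta$. Theorem-Definition~\ref{reducedmap} now gives the statement modulo $2$.

If $L$ is the identity, then \eqref{pairing} has positive determinant. So $P$ preserves orientation, and the chain homotopy is defined over $\bZ$.
\end{proof}

\section{Cobordisms That Are Ribbon up to Homotopy}

Let $W\colon Y_-\to Y_+$ be a rational homology cobordism. Put $\pi=\pi_1(W)$ and $h=|H_1(W,Y_-;\bZ)|$. Write $\overline W\colon Y_+\to Y_-$ for $W$ with the opposite orientation, and $D=W\cup_{Y_+}\overline W$ for the double.

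\subsection{A model for the double}

\begin{defi}
A \emph{model of order $h$} is a cobordism $D_0$ obtained from
$$X_1=(Y_-\times I)\,\#\,n(S^1\times S^3)$$
by surgery on $n$ framed loops $\gamma_j$, whose classes in $H_1(X_1)/H_1(Y_-)=\bZ^n$ have determinant $\pm h$. Its line bundle is required to come from an extension of $w_-$ over the trace of the surgeries.
\end{defi}

\begin{prop}\label{topology}
If $W$ is ribbon up to homotopy, then $D$ is smoothly $h$-cobordant relative to the boundary to a model of order $h$, compatibly with the line bundles. If $K\to W$ is simple, the $h$-cobordism is an $s$-cobordism.
\end{prop}

\begin{proof}
By duality, $H_1(W,Y_+;\bZ\pi)\cong H^3(W,Y_-;\bZ\pi)=0$. So the preimage of $Y_+$ in the universal cover is connected, and $\pi_1(Y_+)\to\pi$ is surjective. By van Kampen's theorem, $\pi_1(D)=\pi$.

We may assume that $K$ has no $0$-cells outside $Y_-$. Since $(K,Y_-)$ is rationally acyclic, it has $n$ cells in each of the dimensions one and two, and its boundary matrix has determinant $\pm h$.

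Regard $U=W\times I$ as a cobordism relative to the boundary from $Y_-\times I$ to $D$, and pull back $w$ to it. As $\dim U=5$, general position lets us represent the cells of $K$ successively by disjoint embedded arcs and discs. Thickening them gives a submanifold $\cN\subset U$, made of a collar of $Y_-\times I$ and $n$ handles of each of the indices one and two. The inclusion $\cN\to U$ realizes the equivalence $K\to W$. The upper boundary $D_0$ of $\cN$ is a model of order $h$.

Let $\cV$ be the closure of $U\setminus\cN$. The dual handles of $\cN$ have index at least three, so $\pi_1(D_0)=\pi_1(\cN)=\pi$. It follows that $\pi_1(\cV)=\pi$. By excision,
$$H_*(\cV,D_0;\bZ\pi)=H_*(U,\cN;\bZ\pi)=0,$$
and by duality $H_*(\cV,D;\bZ\pi)=0$. Thus $\cV$ is an $h$-cobordism. Its torsion relative to $D_0$ is that of $(U,\cN)$, which is the torsion of $K\to W$.
\end{proof}

The next computation is that of \cite{DLVW}, where it is shown that the double of a ribbon cobordism acts by $\pm h$. We go through the argument to check that it holds for light solutions separately.

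\begin{prop}\label{model}
A model of order $h$ satisfies $\phi_0(D_0)\simeq\pm h\cdot\id$.
\end{prop}

\begin{proof}
Only the ordinary instanton equation is used, so one small $\delta$ works for all the metrics below. Trivialize $w$ over the $2$-handles, so that the holonomy around $\gamma_j$ lies in $SU(2)$. Let $\psi$ count the light solutions of index $3n$ on $\hat X_1$ whose holonomies around all the $\gamma_j$ equal $1$, this condition being perturbed to be transverse. Light moduli spaces are compact up to breaking. So a change of metric or a homotopy of the loops changes $\psi$ by a chain homotopy.

Let $X^\circ$ be the common complement of the surgery regions in $X_1$ and $D_0$, and stretch the necks $S^1\times S^2$. The based flat connections on $S^1\times S^2$ form a Morse--Bott family $SU(2)$. Those on $S^1\times D^3$ and on $D^2\times S^2$ are unobstructed. They restrict isomorphically to this whole family and to the point $1$, respectively. Instantons on the necks and on these caps have integral energy, so in a limit of light solutions they are flat.

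For long necks, the gluing theorem \cite{MMR,Taubes} identifies the moduli spaces with the fibre products over these families. Both $\psi$ and $\phi_0(D_0)$ thereby count the light solutions on $X^\circ$ with trivial limiting holonomies, since gluing in flat pieces does not change $\lambda$. Hence $\phi_0(D_0)\simeq\pm\psi$.

Next homotope each $\gamma_j$ to a word in loops in $Y_-\times I$ and the generators of the summands $S^1\times S^3$, and shrink the connected sum necks. The based flat connections on $S^1\times S^3$ form an unobstructed copy of $SU(2)$. So the light moduli space of index $3n$ becomes a union of copies of $SU(2)^n$, one for each light solution of index zero on the product cobordism.

On each copy, the holonomy map is uniformly close to a word map $SU(2)^n\to SU(2)^n$ with constant coefficients. As in \cite{GR}, deform these coefficients to $1$. The induced map on $H^3$ is then the matrix of exponent sums, and the degree is its determinant $\pm h$. Thus $\psi\simeq\pm h\,\phi_0(Y_-\times I)$. Finally, deforming to the translation-invariant perturbation gives $\phi_0(Y_-\times I)\simeq\id$.
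\end{proof}

\subsection{Injectivity}

\begin{thm}\label{main}
Let $W$ be a smooth rational homology cobordism of admissible pairs which is ribbon up to homotopy. Suppose that either $h$ is odd and $\bF$ has characteristic $0$ or $2$, or $K\to W$ is simple and $h\neq0$ in $\bF$. Then $I(\overline W)\circ I(W)$ is an automorphism of $I(Y_-;\bF)_{w_-}$. In particular, $I(W)$ is injective and $I(\overline W)$ is surjective.
\end{thm}

\begin{proof}
Combine Proposition~\ref{topology}, Theorem~\ref{hcob} and Proposition~\ref{model}. In the first case they give $\phi_0(D)\simeq\id$ modulo $2$. In the second they give $\phi_0(D)\simeq\pm h\cdot\id$ over $\bZ$. In both cases $I(D)$ is an isomorphism over $\bF$ by Lemma~\ref{lift}, and $I(D)=\pm I(\overline W)\circ I(W)$.
\end{proof}

The hypothesis can sometimes be checked on fundamental groups.

\begin{lem}\label{criterion}
Suppose that $\pi_1(Y_+)\to\pi$ is surjective, and that $\pi$ is obtained from $\pi_1(Y_-)$ by adding $n$ generators and $n$ relations. If $n=0$, or if $H_2(W,Y_-;\bZ\pi)=0$, then $W$ is ribbon up to homotopy.
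\end{lem}

\begin{proof}
The presentation gives a relative $2$-complex $K$ and a map $K\to W$ inducing an isomorphism on $\pi_1$. Its algebraic mapping cone $C$ is a finite free $\bZ\pi$-complex of Euler characteristic zero. By duality and surjectivity, $H^j(W,Y_-;\,\cdot\,)$ vanishes for $j\geq3$ and all coefficient modules.

Put $k=2$ if $n=0$, and $k=3$ otherwise. The exact sequence of the triple $(W,K,Y_-)$ shows that $C$ has no homology below degree $k$, and no cohomology above degree $k$ with any coefficients. So $C$ is equivalent to a single stably free module of rank zero. Such a module vanishes, because one-sided inverses of square matrices over $\bZ\pi$ are two-sided \cite{Kaplansky}. By Whitehead's theorem, $K\to W$ is a homotopy equivalence.
\end{proof}

\section{Application: Framed Homology and Knot Concordances}

Let $w$ be dual to a circle factor of $T^3$. The relatively $\bZ/8$-graded group $I(Y\#T^3)_w$ consists of two copies of the framed instanton homology $I^\#(Y)$. A cobordism with an arc joining its ends acts through its sum with $T^3\times I$ along that arc \cite{KM11,Scaduto}.

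\begin{thm}\label{framed}
Let $W$ be a smooth rational homology cobordism between closed $3$-manifolds which is ribbon up to homotopy, and let $\bF$ be as in Theorem~\ref{main}. Then $I^\#(W)$ is injective over $\bF$. If $W$ is an $h$-cobordism, it is an isomorphism in characteristics $0$ and $2$.
\end{thm}

\begin{proof}
Remove a neighbourhood of the arc from $W$, and the corresponding ball of $Y_-$ from $K$. By general position, $K\to W$ can be made to restrict to a map between these complements. This map is an isomorphism on $\pi_1$, and by excision on $\bZ\pi$-homology, so it is a homotopy equivalence. Gluing in the punctured $3$-torus shows that the summed cobordism is ribbon up to homotopy. It has the same $h$, and the equivalence is simple if the original one is. Now apply Theorem~\ref{main}.

For an $h$-cobordism we may take $K=Y_-$. The result also applies to $\overline W$, so the two groups have the same dimension.
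\end{proof}

For a knot $J\subset S^3$, let $Y_J$ be the union of its exterior with $F\times S^1$, where $F$ is a torus with one boundary component. The circle factor is glued to the meridian and $\partial F$ to the longitude. Let $w$ be dual to a non-separating curve in $F$, and let $\Sigma$ be the union of $F$ with a Seifert surface. The group $\KHI(J,j)$ of \cite{KM10} is the simultaneous generalized eigenspace in $I(Y_J;\bC)_w$ of the operators $\mu(\mathrm{pt})$ and $\mu(\Sigma)$, with eigenvalues $2$ and $2j$.

\begin{thm}\label{knots}
Let $S\subset S^3\times I$ be a smooth concordance from $J_-$ to $J_+$. Suppose that its exterior is homotopy equivalent, relative to the exterior of $J_-$, to a finite relative $2$-complex. Then $S$ induces an injection
$$\KHI(J_-,j)\longrightarrow\KHI(J_+,j)$$
for every $j$.
\end{thm}

\begin{proof}
Glue $F\times S^1\times I$ to the exterior of $S$. This gives an integral homology cobordism $W\colon Y_{J_-}\to Y_{J_+}$ of admissible pairs which is ribbon up to homotopy. By Theorem~\ref{main}, $I(W)$ is injective over $\bC$. The surfaces $\Sigma_\pm$ are dual to the restrictions of a single class in $H^1(W;\bZ)$, so they are homologous in $W$. Hence $I(W)$ intertwines both operators and preserves their generalized eigenspaces.
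\end{proof}

\begin{rmk}\label{limits}
Surjectivity of $\pi_1(Y_+)\to\pi_1(W)$ is not enough by itself. A punctured contractible manifold bounded by $\Sigma(2,5,7)$ is a simply connected homology cobordism from $\Sigma(2,5,7)$ to $S^3$, and $\dim I^\#(\Sigma(2,5,7))>1$. If $\pi_1(Y_-)\to\pi_1(W)$ is also assumed injective, we do not know whether $W$ must be ribbon up to homotopy, or whether $I(W)$ must be injective.
\end{rmk}

\begin{thebibliography}{DLVW22}

\bibitem[BJ17]{BJ} D.~Borisov and D.~Joyce, \emph{Virtual fundamental classes for moduli spaces of sheaves on Calabi--Yau four-folds}, Geom. Topol. 21 (2017).

\bibitem[Cha74]{Chapman} T.~A. Chapman, \emph{Topological invariance of Whitehead torsion}, Amer. J. Math. 96 (1974).

\bibitem[Dae20]{Daemi} A.~Daemi, \emph{Chern--Simons functional and the homology cobordism group}, Duke Math. J. 169 (2020).

\bibitem[DLVW22]{DLVW} A.~Daemi, T.~Lidman, D.~S. Vela-Vick and C.-M.~M. Wong, \emph{Ribbon homology cobordisms}, Adv. Math. 408 (2022); arXiv:1904.09721.

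\bibitem[Don87]{Don87} S.~K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. 26 (1987).

\bibitem[Don02]{Don02} S.~K. Donaldson, \emph{Floer homology groups in Yang--Mills theory}, Cambridge University Press, 2002.

\bibitem[DK90]{DK} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[FS92]{FS} R.~Fintushel and R.~Stern, \emph{Integer graded instanton homology groups for homology three-spheres}, Topology 31 (1992).

\bibitem[FQ90]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[GR62]{GR} M.~Gerstenhaber and O.~Rothaus, \emph{The solution of sets of equations in groups}, Proc. Nat. Acad. Sci. U.S.A. 48 (1962).

\bibitem[Gor81]{Gordon} C.~McA. Gordon, \emph{Ribbon concordance of knots in the $3$-sphere}, Math. Ann. 257 (1981).

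\bibitem[Kap69]{Kaplansky} I.~Kaplansky, \emph{Fields and rings}, University of Chicago Press, 1969.

\bibitem[KL13]{KL} Y.-H. Kiem and J.~Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[KM10]{KM10} P.~B. Kronheimer and T.~S. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).

\bibitem[KM11]{KM11} P.~B. Kronheimer and T.~S. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011).

\bibitem[MZ21]{MZ} M.~Miller and I.~Zemke, \emph{Knot Floer homology and strongly homotopy-ribbon concordances}, Math. Res. Lett. 28 (2021); arXiv:1903.05772.

\bibitem[MMR94]{MMR} J.~Morgan, T.~Mrowka and D.~Ruberman, \emph{The $L^2$-moduli space and a vanishing theorem for Donaldson polynomial invariants}, International Press, 1994.

\bibitem[Sav20]{Savvas} M.~Savvas, \emph{Cosection localization and vanishing for virtual fundamental classes of d-manifolds}, arXiv preprint, 2020.

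\bibitem[Sca15]{Scaduto} C.~Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. 8 (2015).

\bibitem[Tau93]{Taubes} C.~H. Taubes, \emph{$L^2$ moduli spaces on $4$-manifolds with cylindrical ends}, International Press, 1993.

\bibitem[Weh04]{Wehrheim} K.~Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\bibitem[Zem19]{Zemke} I.~Zemke, \emph{Knot Floer homology obstructs ribbon concordance}, Ann. of Math. 190 (2019); arXiv:1902.04050.

\end{thebibliography}

\end{document}
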